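\documentclass[11pt]{article}
\title{The Homfly polynomials of knots fill a congruence class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\s}{\sigma}
\newcommand{\ot}{\otimes}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\maketitle

\begin{abstract}
Seifert determined which polynomials are Alexander polynomials of knots.
We prove a realization theorem for the Homfly polynomial: there is a
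polynomial $\Theta\neq 0$ such that every element of $\Z[v^{\pm2},z^2]$
congruent to $1$ modulo $\Theta$ is the Homfly polynomial of ribbon knots of
arbitrarily large braid index. The Jones polynomial has the same property.
The proof uses the Berkovich spectrum of a ring whose norm is defined by tangles.
\end{abstract}

\section{Introduction}

Dasbach and Lin \cite{DL} showed that a bound on the braid index or on the
crossing number forces relations among the Vassiliev invariants which come
from the Homfly polynomial $P(v,z)$. It is natural to ask which restrictions
on $P$ survive when no such bound is imposed, and whether $P$ in turn bounds
the complexity of a knot.

For the Alexander polynomial the first question was settled by Seifert
\cite{Sei}. For the Jones polynomial the description of its values, and the
existence of a non-trivial knot with value $1$, open the problem list
\cite{Oht}. The closest results we know are the following. Kawauchi \cite{Kaw}
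prescribed finitely many of the coefficients of the powers of $z$ in $P$.
Eliahou and Fromentin \cite{EF} found knots whose Jones polynomial is trivial
modulo $2^r$. Eliahou, Kauffman and Thistlethwaite \cite{EKT} constructed links
with trivial Jones polynomial, and Kanenobu \cite{Kan} constructed infinitely
many knots with the same Homfly polynomial.

We will realize a whole coset of an ideal, exactly.

\begin{theorem}\label{homfly}
There is a non-zero $\Theta\in\Z[v^{\pm2},z^2]$ such that, for every
$f\in\Z[v^{\pm2},z^2]$, the polynomial $1+\Theta f$ is the Homfly polynomial
of ribbon knots of arbitrarily large bridge number, and hence of arbitrarily
large braid index.
\end{theorem}

\begin{theorem}\label{jones}
The same holds for the Jones polynomial, with $\Z[t^{\pm1}]$ in place of
$\Z[v^{\pm2},z^2]$.
\end{theorem}

Thus a single congruence suffices for a polynomial to be realized, whatever
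the size, signs or number of its coefficients. The case $f=0$ gives
non-trivial knots with trivial polynomial. For these the
Morton--Franks--Williams bound \cite{Mor,FW} on the braid index equals $1$.

The proof constructs an operation on tangles which adds a prescribed amount to
the skein class. This requires solving one linear equation exactly by a
tangle. In Section~\ref{add} we show that ratios of skein coefficients can be
added and multiplied at the cost of a fixed factor. This defines a norm on a
ring of rational functions, and all elements of small norm are realized
(Section~\ref{norm}). For the Jones polynomial the norm turns out to be zero.
For the Homfly polynomial it only detects large values of $z$, and in
Section~\ref{braid} a closed braid makes the solution of our equation small there.

We borrow three ideas. Antiparallel twists reduce the Homfly skein relation to
a planar calculus \cite{Jae,ALM}. Our tangles collapse when one band is cut,
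as in the theory of claspers \cite{Hab}. The use of a spectrum to remove a
bounded loss is modelled on Strassen \cite{Str}.

\section{Tangles which retract}\label{retract}

We consider oriented tangles up to isotopy and modulo
$v^{-1}L_+-vL_-=zL_0$. A split unknot counts $\delta=(v^{-1}-v)/z$. Put
$$\theta=v^2,\qquad \Lambda=\Z[\theta^{\pm1},z^2],\qquad
\eta=\frac{vz}{\delta}=\frac{\theta z^2}{1-\theta},\qquad m=1-\theta-2\eta .$$
Sections \ref{retract}--\ref{norm} treat two cases at once. In the
\emph{Homfly case} $v$ and $z$ are independent. In the \emph{Jones case}
$v=t$ and $z=t^{1/2}-t^{-1/2}$.

A \emph{band} is a pair of neighbouring strands, the left one oriented
upwards and the right one downwards. A tangle $i\to j$ has $i$ bands at the
bottom and $j$ at the top. Tangles are composed like maps, and $\ot$ is
juxtaposition. Let $\iota:0\to1$ be the cup and $\pi:1\to0$ the cap. Let
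$\mu:2\to1$ cap off the two middle strands, and let $\mu^*:1\to2$ be its
reflection. Put $e=\iota\pi/\delta$ and $p=1-e$. Inserting $1=e+p$ on a band
splits a computation into a term where the band is \emph{idle} and a term
where it is \emph{active}. An idle band continues upwards as a cup, and
$p\iota=0$.

Let $h$ be the full twist of a band with two positive crossings, and let
$k:2\to2$ be the same twist on the two middle strands. Then
$$h^x=e+\theta^xp,\qquad k=\theta+vz\,\mu^*\mu .$$
A tangle is \emph{flat} if it is built from crossingless tangles and powers
of $h$ and $k$. It is then a linear combination of crossingless diagrams, and
these diagrams are linearly independent. A tangle $T:i\to j$ is
\emph{retractable} if $T\iota^{\ot i}$ is isotopic to $\iota^{\ot j}$. A
retractable $U:1\to1$, flat or not, equals $e+up$ for a scalar $u$, its
\emph{value}.

A \emph{fork} is a flat retractable tangle $X:1\to2$. With
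$$\va=p\ot\iota,\qquad \vb=\iota\ot p,\qquad \vc=vz\,(p\ot p)\mu^*p$$
we have $vz\,\mu^*p=\vc+\eta(\va+\vb)$, and we write
$$Xp=a(X)\va+b(X)\vb+c(X)\vc .$$
When the twists of $X$ are expanded, each smoothing contributes a factor $vz$
and creates at most one circle, and $vz\delta=1-\theta$. Each smoothing also
changes the parity of the number of components of a closure. So $Xp$ is a
$\Lambda$-linear combination of $\va$, $\vb$ and $vz\mu^*p$. In particular
$c(X)\in\Lambda$. If $c(X)\ne0$ we call $w(X)=a(X)/c(X)$ the \emph{ratio} of $X$.

\begin{proposition}\label{forks}
\begin{enumerate}
\item There is a fork $\tau$ with $b(\tau)=z^2(\theta+\theta^{-1}-z^2)$ and
$c(\tau)=\theta^{-1}(1-\theta)(\theta-z^2)$.
\item For every flat retractable $U$ of value $u\neq1$ there is a fork $Z_U$
with $c(Z_U)=(1-u)b(\tau)c(\tau)$, such that $w(Z_U)-u/c(Z_U)$ does not depend
on $U$.
\item There are flat retractable $U_0,U_1$ whose values satisfy
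$$1-u_0=(1-\theta)(\theta-z^2),\qquad
1-u_1=(1-\theta)m\,c(\tau)\bigl(1+(1-\theta)z^2\bigr).$$
\end{enumerate}
\end{proposition}

\begin{proof}
Put $S=h\ot h^{-1}$. It does not change the isotopy class of a tangle $0\to2$,
because the two twists are along the same curve on a four-punctured sphere.
So $g=k^{-1}Sk$ and its inverse are retractable.

On $\va,\vb,\vc$ the map $S$ has eigenvalues $\theta,\theta^{-1},1$, and $\mu$
takes the values $1,1,m$ (times $p$). With $\rho=\vc+\eta(\va+\vb)$ we have
$$kx=\theta x+\mu(x)\rho,\quad k^{-1}x=\theta^{-1}(x-\mu(x)\rho),\quad
\mu k=\mu,\quad \mu(S^{\pm1}\rho)=(1-\theta)(1+z^2).$$
Let $\tau=g(1\ot\iota)$ and $U_0=\mu\tau$. Then
$u_0=\theta^2+(1-\theta)(1+z^2)$ and
$g\va=\theta^{-1}(\theta^2\va+S\rho-u_0\rho)$, which gives (1).

Let $Z_U=g^{-1}(U\ot1)\tau$. Then $Z_Up=u\va+(1-u)b(\tau)g^{-1}\vb$. By
symmetry, $g^{-1}\vb$ has $\vc$-coordinate $c(\tau)$. This gives (2).

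Finally let $U_1=h^{-1}\mu g^{-1}(h\ot h)\tau$. Then
$u_1=1+(\theta-1)c(\tau)\mu(g^{-1}\vc)$, and
$\mu(g^{-1}\vc)=m(1+(1-\theta)z^2)$.
\end{proof}

The forks $Z_+=Z_h$ and $Z_-=(h\ot1)Z_{h^{-1}}$ satisfy $c(Z_-)=-c(Z_+)\ne0$.

\begin{proposition}\label{comparator}
For all integers $i,j,l$ there is a flat tangle $M:2\to2$, called a
\emph{comparator}, with the following properties.
\begin{enumerate}
\item Both $M(1\ot\iota)$ and $M(\iota\ot1)$ are isotopic to $1\ot\iota$.
\item As a Laurent polynomial in $\theta^i,\theta^j,\theta^l$, it has a
coefficient which is a non-zero multiple of $\mu^*p\mu(p\ot p)$.
\item The coefficient of the identity diagram in $M$ is
$\theta^j(\theta^l-1)\kappa/\delta$, where $\kappa$ divides $c(M\tau)$ in
$\Z[v^{\pm1},z^{\pm1},(1-\theta)^{-1}]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $G=k^{-j}S^i$, $\nu=G\mu^*$, $Q=1\ot\pi\mu\ot1$ and
$$O=(1\ot1\ot\pi)(k^l\ot1)(1\ot k^{-l})(1\ot\iota\ot1),\qquad
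M=OG^{-1}Q(\nu\ot\nu).$$
Opposite twists on the two ends of a pair of nested cups cancel. Hence there
are isotopies $\nu\iota=\mu^*\iota$ and $O\mu^*=1\ot\iota$. If one input is a
cup, $Q(\nu\ot\nu)$ therefore becomes $\nu$, and (1) follows.

Write $\nu p=(\alpha(1\ot\iota)+\beta(\iota\ot1)+\lambda\mu^*)p$ and
$\kappa=\delta\alpha\beta+\lambda(\alpha+\beta)$. Multiplying out the nine
terms gives
\begin{equation}\label{nine}
Q(\nu\ot\nu)(p\ot p)=(\kappa+\lambda\,\nu p\mu)(p\ot p)
+\text{a term which factors through }\pi\mu .
\end{equation}
Since $OG^{-1}\nu=1\ot\iota$, only the term with $\kappa$ contributes to
$c(M\tau)$ or to the identity diagram. The identity has coefficient $\theta^j$
in $G^{-1}$ and $(\theta^l-1)/\delta$ in $O$. This proves (3).

For (2) take the highest power of $\theta^i$ and the lowest powers of
$\theta^j$ and $\theta^l$. Up to signs and powers of $\delta$, the tangle
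$\nu$ becomes $(1\ot\iota-\mu^*/\delta)p$, the tangle $G^{-1}$ becomes
$(\iota\ot p)\mu$, and $O(\iota\ot p)$ becomes $\mu^*p$. For this $\nu$ one
finds $\mu Q(\nu\ot\nu)=-\mu(p\ot p)/\delta$.
\end{proof}

Exchanging left and right gives a \emph{mirrored comparator}, which sends a
cup to its left output.

\begin{proposition}\label{generic}
Consider a closed planar network whose nodes are copies of $\tau,\mu,\mu^*$
and comparators, each comparator with its own exponents. Let every connecting
band carry $p$ or its own power of $h$. Replace each comparator by the graph of
$\mu^*\mu$. If the resulting trivalent graph is connected and has no bridge,
then the network has non-zero value for suitable exponents. Finitely many such
conditions can be met at once.
\end{proposition}

\begin{proof}
The value is a Laurent polynomial in the $\theta^x$, where $x$ runs through the
exponents. One of its coefficients is a non-zero multiple of the value of the
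graph with $p$ on every edge. Expand each $p=1-e$. If the graph has $F$ faces,
the term without $e$ is $\delta^F$. A term with $j\geq1$ idle edges has at most
$F+j-2$ circles, since there is no bridge, and it carries a factor
$\delta^{-j}$. So the Laurent polynomial is non-zero. Finitely many non-zero
Laurent polynomials stay non-zero for sufficiently separated exponents.
\end{proof}

Below, the forks whose coefficient $c$ must be non-zero are networks in which
every edge lies on an upward path from the input to an output. Their closures
with $\mu$ have no bridge, so Proposition~\ref{generic} applies. We always
choose the exponents accordingly. By Proposition~\ref{comparator}(2) we may also
assume that each comparator satisfies $c(M\tau)\neq0$ and
\begin{equation}\label{gate}
(\pi\ot p)M=\kappa'\,p\mu(p\ot p),\qquad \kappa'\ne0 .
\end{equation}
Here we use that the flat maps $2\to1$ with all three bands active form a
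one-dimensional space.

\section{Adding and multiplying ratios}\label{add}

Fix $n\ge2$ and $d\in\{1,2\}$, and forks $X_i,Z_i,Z_i'$ $(1\le i\le n)$ with
non-zero coefficients $c$. Put $w_i=w(X_i)$. We build a tangle $N:1\to3$.

Split the input into $n$ bands by copies of $\tau$, and apply $X_i$ to the
$i$-th band. Split the left output of $X_i$ into $3d+1$ bands by copies of
$\tau$. Split its right output into three bands by $Z_i$ and $Z_i'$. Pass all
these bands through a \emph{sorter}, that is, a bubble sort network of mirrored
comparators. If $j$ inputs of the sorter are cups, then so are its $j$ leftmost
outputs. The outputs of $N$ are the first output of the sorter, the next $3d$
outputs merged by $\mu$, and the remaining outputs merged by $\mu$.

For $j=0,1$ define the fork
$$X^j=(h^{-j}\mu\ot h^{-j})(1\ot M)(M\ot1)(1\ot h^j\ot h^j)N .$$
The twists required by Proposition~\ref{generic} are understood, and are the
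same for both $j$. Let $X_*$ be $X^0$ with all $X_i,Z_i,Z_i'$ equal to $\tau$.
For a set $I$ of $d$ indices, put $X_i=1\ot\iota$ for $i\in I$ and $\tau$ in all
other places. Then $N=\iota\ot N_I$ for a fork $N_I$. We have $c(X_*)\neq0$ and
$c(N_I)\neq0$.

\begin{proposition}\label{network}
For $j=0,1$,
\begin{equation}\label{top}
c(X^j)=c(X_*)\prod_i c(X_i)c(Z_i)c(Z_i')/c(\tau)^3 .
\end{equation}
Furthermore $w(X^1)-w(X^0)=\sum_{|I|\le d}g_I\prod_{i\in I}w_i$, where the $g_I$
do not depend on the $X_i$. For $|I|=d$, up to a power of $\theta$ independent
of $I$,
\begin{equation}\label{slope}
g_I=\frac{(\theta-1)\,m\,c(\tau)^{3d}\,c(N_I)}
{c(X_*)\prod_{i\in I}c(Z_i)c(Z_i')} .
\end{equation}
\end{proposition}

\begin{proof}
Insert $e+p$ on all bands below the sorter. If one of them is idle, the first
output of $N$ is a cup. If any output of $N$ is idle or a cup, the right output
of $X^j$ is a cup. So only terms in which all these bands are active contribute
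to $c(X^j)$. In such terms each fork is a multiple of $\vc$, and the four twists
$h^{\pm j}$ cancel. This gives (\ref{top}).

Now consider $a(X^1)-a(X^0)$. If more than $3d$ inputs of the sorter are idle,
the first two outputs of $N$ are cups, and the term does not depend on $j$. In
the other terms the input and the left output of every $X_i$ are active. The
right output of $X_i$ is idle for $i$ in a set $I$ with $|I|\le d$. Thus $X_i$
contributes $a(X_i)$ for $i\in I$ and $c(X_i)$ otherwise. Division by
(\ref{top}) gives a polynomial of the stated form.

If $|I|=d$, all the remaining inputs of the sorter are active, and the first
output of $N$ is a cup. The last two comparators then disappear. The map
$h^{-1}\mu(h\ot h)-\mu$ kills $\va$ and $\vb$ and sends $\vc$ to
$(\theta-1)mp$. This gives (\ref{slope}).
\end{proof}

Let $\cC\subset\Lambda$ be the set of non-zero coefficients $c(X)$ of forks.
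Let $\cD$ be the set of their divisors in $\Lambda$, and $\cG$ the group
generated by $\cD$. Let $\Delta_n$ be the set of sums of $n$ differences of
ratios of forks.

\begin{corollary}\label{closure}
\begin{enumerate}
\item $\cD$ is closed under products. It contains $z^2$, $(1-\theta)m$ and all
$1-\theta^x$ with $x\ne0$.
\item There is $g_1\in\cG$ with $(g_1/c)\Delta_4\subset\Delta_2$ for all
$c\in\cC$.
\item There is $g_2\in\cG$ with $g_2\Delta_1\Delta_1\subset\Delta_4$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The listed elements come from Proposition~\ref{forks}. Given forks
$X_1,\dots,X_l$, use (\ref{top}) with these, with $l$ further $X_i$ equal to
$Z_{U_0}$, and with $Z_i=Z_i'=\tau$. Since $c(\tau)^2$ divides $c(Z_{U_0})$, the
result is a multiple of $c(X_1)\cdots c(X_l)$.

(2) Take $n=4$, $d=1$, $Z_i=N_{\{i\}}$ and $c(Z_i')=c$. Then
$(g_1/c)\sum w_i+g_\emptyset\in\Delta_1$ for a fixed $g_1\in\cG$. Subtract two
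such elements.

(3) Take $n=d=2$, and form the difference in each of the two variables.
\end{proof}

We need one variant, which turns an element of $\Delta_2$ into a single tangle.

\begin{proposition}\label{port}
There are $\gamma_1,r_0\in\Lambda[\cD^{-1}]$ and $\beta_0,\beta_1\in\cG$ such
that the following holds for every $s\in\Delta_2$.
\begin{enumerate}
\item Some fork has $c=J(\gamma_1+\beta_1s)$ with $0\ne J\in\Lambda$.
\item There is a flat tangle $\cS:2\to1$ such that $\cS(1\ot\iota)$ is isotopic
to $\iota\pi$, and
$$p\,\cS=J'\bigl(\pi\ot p+r\,vz\,p\mu(p\ot p)\bigr),\qquad
r=r_0+\beta_0s,\quad J'\neq0 .$$
There is another such tangle with $-J'$ in place of $J'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $s=w_1-w_2+w_3-w_4$ and take $n=4$, $d=1$. Modify $N$ as follows. Replace
the lowest $\tau$ by a fork $X_0$ with $c(X_0)\neq0$. Feed one more band, from
a new input on the left, directly into the sorter. Merge the first four outputs
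of the sorter, and merge the rest. Call the result $\cN:2\to2$, and put
$J=\prod_{i=0}^4c(X_i)$.

Both outputs of $\cN$ can be active only if at most three inputs of the sorter
are idle. So the right input is active. If the new band is idle, no right
output of an $X_i$ is idle. If it is active, at most one is. As in
Proposition~\ref{network},
$$(p\ot p)\cN\vb=J\alpha\,\vc,\qquad
(p\ot p)\cN\vc=J\Bigl(\gamma+\sum\beta^{(i)}w_i\Bigr)\vc,$$
with constants independent of the $X_i$. Let $\cN_i$ be $\cN$ with
$X_i=1\ot\iota$ and $\tau$ in all other places. Up to a common factor in $\cG$,
we have $\beta^{(i)}=c(\cN_i\tau)/c(Z_i)c(Z_i')$. Choose $Z_i=\cN_i\tau$, and
let $Z_i'$ be alternately $Z_+$ and $Z_-$. Then $\sum\beta^{(i)}w_i=\beta s$
with $\beta\in\cG$.

Put the same twist $h^x$ on the twelve bands which leave the $Z_i,Z_i'$ for the
sorter. This multiplies $\beta$ by $\theta^{9x}$. As a polynomial in $\theta^x$,
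the constant $\alpha$ has non-zero leading coefficient by
Proposition~\ref{generic}. So we may assume $\alpha\neq0$. Then $\alpha\in\cG$,
because $J\alpha=c(\cN(\iota\ot1))$.

The fork $\cN\tau$ has $c=J(b(\tau)\alpha+c(\tau)(\gamma+\beta s))$. This proves
(1), and shows $\gamma\in\Lambda[\cD^{-1}]$.

For (2) put $\cS=(\pi\ot1)M\cN$. If the right input is a cup, the left input is
the only band in the sorter which is not a cup. It passes through unchanged, up
to twists, and is capped. By (\ref{gate}), $p\cS$ has the stated form with
$r=(\gamma+\beta s)/(\eta\alpha m)$. The choices $X_0=Z_\pm$ give opposite
factors $J'$.
\end{proof}

\section{A norm on the ratios}\label{norm}

\begin{proposition}\label{ring}
There is a subring $R$ of the fraction field of $\Lambda$, containing
$\Lambda[\cD^{-1}]$, with a submultiplicative seminorm such that:
\begin{enumerate}
\item Every element of sufficiently small norm lies in $\Delta_2$.
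\item The $\theta^x$, and the $1/c$ with $c\in\cC$, have bounded norm.
\item There is $\varepsilon\in R$ with $\|\varepsilon\|<1$ and
$\varepsilon^{-1}\in\Lambda$.
\item A non-zero element of $R$ which is a unit of the completion $\hat R$ is a
unit of $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\cB=g_2(g_1/c(\tau))^3\Delta_2$. By Corollary~\ref{closure},
$$\cB\cB\subset\cB,\qquad (g_1/c)(\cB+\cB)\subset\cB\quad(c\in\cC).$$
Also $0\in\cB=-\cB$. Since $w((1\ot h)X)=\theta^{-1}w(X)$, we have
$\theta\cB=\cB$. The difference
$$w(Z_h)-w(Z_{h^{-1}})=\frac{1+\theta}{(1-\theta)b(\tau)c(\tau)}$$
lies in $\cG$, so there is some $b_0\in\cB\cap\cG$.

As in Corollary~\ref{closure}(1), choose $c_0\in\cC$ of the form (\ref{top})
such that $\varepsilon_0=g_1b_0/c_0$ has its inverse in $\Lambda$. Replacing one
$Z_{U_0}$ by $Z_h$ shows that $c_0/(\theta-z^2)\in\cC$ as well. Now
$\varepsilon_0\in\cB$ and $\varepsilon_0(\cB+\cB)\subset\cB$. So
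$R=\bigcup_n\varepsilon_0^{-n}\cB$ is a ring with $1$.

For $c\in\cC$ we have $c_0/c\in\varepsilon_0^{-1}\cB$. Hence $\theta-z^2\in R$,
and $\Lambda\subset R$. Taking $c$ divisible by $c_0x$ shows that each
$x\in\cD$ is a unit of $R$. Define
$$\|f\|=\inf\Bigl\{\sum2^{n_i}:\ f=\sum\varepsilon_0^{-n_i}b_i,\ n_i\in\Z,\
b_i\in\cB\Bigr\}.$$
Then (2) is clear, and (3) holds with $\varepsilon=\varepsilon_0^2$.

Suppose $\|f\|<1$. Two terms with the same exponent $n$ can be merged into one
with exponent $n+1$. So we may assume that the $n_i$ are distinct and negative.
Adding the terms in increasing order gives $f\in\cB$. Since $\cB$ is $\Delta_2$
times a unit, (1) follows.

For (4) it suffices to invert $1+f\neq0$ when $f$ is small. Fix a small $s_0$
with $\gamma_2=\gamma_1+\beta_1s_0\ne0$. Then
$s=s_0+\gamma_2f/\beta_1\in\Delta_2$. By Proposition~\ref{port}(1),
$J\gamma_2(1+f)$ lies in $\cC$, so it is a unit of $R$.
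\end{proof}

We use two results of Berkovich \cite[Theorems 1.2.1 and 1.3.1]{Ber}. A non-zero
commutative Banach ring has a bounded multiplicative seminorm. The spectral
radius $\lim\|f^n\|^{1/n}$ is the maximum of $|f|$ over all such seminorms.

\begin{proposition}\label{spectrum}
Every bounded multiplicative seminorm on $\hat R$ is non-archimedean and
satisfies $|\theta|=1$ and $|z^2|>1$.
\end{proposition}

\begin{proof}
By Proposition~\ref{ring}(2), $|\theta|=1$, and $|1-\theta^x|$ is bounded below
for $x\ne0$. An archimedean seminorm is a power of the absolute value of a
homomorphism to $\mathbb C$. But the powers of a point on the unit circle come
arbitrarily close to $1$. So the seminorm is non-archimedean. If $|z^2|\le1$, it
is at most $1$ on $\Lambda$, contradicting Proposition~\ref{ring}(3).
\end{proof}

\begin{corollary}\label{all}
In the Jones case $\Delta_2=\Q(t)$.
\end{corollary}

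\begin{proof}
Here $z^2$ is integral over $\Z[\theta^{\pm1}]$, so there is no such seminorm
and $\hat R=0$. By Proposition~\ref{ring}(1) and (4), $\Delta_2=R$ and $R$ is a
field.
\end{proof}

In the Homfly case write $z=q-q^{-1}$ and $t=q^2$. Let $\Omega$ be the ring
$\Z[v^{\pm1},q^{\pm1}]$ with all non-zero $1-\theta^it^j$ inverted.

\begin{corollary}\label{extension}
In the Homfly case there is a Banach ring $\tilde R$, free of finite rank over
$\hat R$, and a homomorphism $\Omega\to\tilde R$ extending $\Lambda\to\hat R$,
such that $t^{-n}\to0$ in $\tilde R$.
\end{corollary}

\begin{proof}
By Proposition~\ref{spectrum}, $y=z^{-2}$ has spectral radius less than $1$, and
$2$ has spectral radius at most $1$. By binary expansion, the integers up to
$4^n$ have norm $e^{o(n)}$. So the series $x=y-2y^2+5y^3-\cdots$ with Catalan
coefficients converges in $\hat R$, and $x=y(1-x)^2$. Then $x$ is a unit of
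spectral radius less than $1$, and $t=x^{-1}$ satisfies $t-2+t^{-1}=z^2$. Adjoin
square roots of $\theta$ and $t$. The elements $1-\theta^it^j$ are units, by the
geometric series if $j\neq0$ and by Corollary~\ref{closure}(1) if $j=0$.
\end{proof}

\section{A tangle which adds}\label{braid}

\begin{theorem}\label{adder}
In both cases there is a scalar $\Psi\neq0$ with the following property. For
retractable tangles $U,V:1\to1$ with values $u,u'$, there are retractable tangles
$\Gamma_\pm(U,V)$ with values $u\pm\Psi u'$. They contain $V$ on a band, and
cutting this band just below $V$ leaves $U$ and a split unknot.
\end{theorem}

In both cases we construct a retractable tangle containing $U$, $V$ and tangles
$\cS$ from Proposition~\ref{port}, with the stated property under cutting. The
term in which the band of $V$ is idle is then $U$. So the value is
\begin{equation}\label{value}
u+u'(u\,\Phi+\Psi),
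\end{equation}
where $\Phi$ and $\Psi$ come from replacing $V$ by $p$, and $U$ by $p$ and by $e$
respectively. We have to arrange $\Phi=0$ and $\Psi\ne0$. Changing the sign of
one factor $J'$ then changes the sign of $\Psi$.

\begin{proof}[Proof in the Jones case]
Close the right band of $(1\ot\cS)(\mu^*U\ot V)M$. A cup entering $V$ turns $\cS$
into $\iota\pi$ and returns to the right input of $M$. This gives the property
under cutting. It also gives retractability, since a cup at the left input of $M$
sends a cup into $V$.

We have $\Phi=J'(\phi_0+r\phi_1)$ and $\Psi=J'r\psi_1$. The constant term of
$\Psi$ vanishes because there the output is a cup. After $M$ is replaced by the
graph of $\mu^*\mu$ and idle edges are deleted, the closed graphs for
$\phi_0,\phi_1,\psi_1$ have no bridge. So we may assume that all three are
non-zero, as in Proposition~\ref{generic}. By Corollary~\ref{all} we can take
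$r=-\phi_0/\phi_1$.
\end{proof}

For the Homfly case we recall the skein algebra of tangles with $k$ upward and
$l$ downward strands over $\Q(v,q)$; see \cite{KM,HM}. It is semisimple. Its
irreducible modules are indexed by pairs of partitions $(\lambda,\lambda')$ with
$k-|\lambda|=l-|\lambda'|=j\geq0$, and they branch like the mixed tensor
representations of $GL_N$ for large $N$. Moreover:
\begin{itemize}
\item The full twist acts by $\theta^it^c$. Here $c$ is the sum of the contents
of the boxes of $\lambda$ and $\lambda'$, and $i$ depends only on $k,l,j$.
\item If $j=0$, the module is the tensor product of the Hecke algebra modules for
$\lambda$ and $\lambda'$. Tangles which factor through fewer strands act as zero.
\item The closure of a tangle is the sum of its traces, weighted by quantum
dimensions. By Weyl's product formula these weights are units of $\Omega$.
\end{itemize}

\begin{proof}[Proof in the Homfly case]
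\emph{The tangle.} Turn $\cS$ into a tangle on an upward strand and a band as
follows. Bend the downward strand of its left input to the top left, so that it
crosses the other strand of that input once, positively. Then $p\cS$ becomes
$$J'\,p\bigl(1+r(vz\s-\eta)\bigr)p,$$
where $\s$ is the crossing of the two upward strands. We call this a \emph{site}.
A cup entering a site leaves it as a cup, and the single strand then passes
straight through. The crossing $\s$ has eigenvalues $vq$ and $-v/q$. Let $y^+$
and $y^-$ be the corresponding values of $1+r(vz\s-\eta)$.

We braid six objects: two upward strands $Z$, three \emph{main} bands $B$ and one
\emph{outer} band $E$. Let $\s_i$ exchange the objects in positions $i$ and
$i+1$. Let $T_I$ be the full twist on all strands of the objects in the positions
$I$. Starting from the order $(Z,B,B,Z,B,E)$, apply from left to right:
\begin{enumerate}
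\item $T_{12}^{-30n}$, then $\s_2^{-1},\s_3,\s_4^{-1}$. The order is now
$(Z,B,Z,B,B,E)$.
\item Sites with parameters $r_1$ on positions $1,2$ and $r_2$ on positions
$3,4$, then $T_{12}^{-n},T_{34}^{-n},T_{123456}^{3n}$.
\item $\s_2,\s_1,\s_3,\s_2$, then $T_{345},T_{3456}^{-1}$.
\item $\s_4,\s_3^{-1},\s_2$, then $T_{12}^{-30n}$.
\item $\s_2,\s_1,\s_2,\s_5$, giving the order $(B,B,Z,Z,E,B)$. Then
$T_{345}^{-3n},T_{45}$, and one positive crossing between the strand in position
$4$ and the upward strand of $E$.
\item A comparator on positions $5,6$, then $U\ot V$ on these positions, then
$\s_5^{-1},\s_2^{-1},\s_1^{-1}$.
\end{enumerate}
Close this up, and cut $E$ open between steps 5 and 6 to get a tangle $1\to1$.

The main bands are permuted cyclically. So a cup entering $V$ can be pulled along
all three of them, through both sites, to the right input of the comparator. Once
they are gone, the twists on $(Z,Z,E)$ cancel, and the two strands $Z$ cross
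once. They close to an unknot, which the crossing in step 5 absorbs into $E$. This
gives the property under cutting. A cup at the input sends a cup into $V$, by
Proposition~\ref{comparator}(1). So the tangle is retractable.

Up to non-zero factors, $\Phi$ and $\Psi$ are the values $\Phi_n(r_1,r_2)$ and
$\Psi_n(r_1,r_2)$ of the closed diagram, with $p$ at the cut and with the factors
$J'$ omitted. Both are affine in each $r_i$.

\emph{The leading term of $\Phi_n$.} Expand the twists which depend on $n$ in
their eigenprojections. These are polynomials in the twists with coefficients in
$\Omega$. So $\Phi_n$ is a finite sum of terms $\chi^n\varphi_\chi(r_1,r_2)$,
where $\chi$ is a monomial in $\theta,t$ and $\varphi_\chi$ has coefficients in
$\Omega$. The exponent of $t$ in $\chi$ is
$$-30(c_1+c_4)+3(c-c_5)-(c'+c'').$$
Here $c_1,c_4,c_5$ are the contents for the twists in steps 1, 4 and 5, and
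$c',c'',c$ are those for the three twists in step 2. We have
$|c_1|,|c_4|,|c'|,|c''|\le1$, $c\le21$ and $c_5\ge-3$.

If $c_1$ or $c_4$ is not $-1$, the exponent is at most $104$. Otherwise the module
$(\lambda,\lambda')$ for all ten strands has $\lambda\neq(6)$, and there are the
following cases.
\begin{itemize}
\item $j=0$ and $\lambda$ has two rows. Then $c_5\ge0$ and $c\le15$. The value
$c-c_5=15$ occurs only for $(\lambda,\lambda')=((5,1),(4))$ and $c_5=0$.
\item $j=0$ and $\lambda$ has more rows. Then $c-c_5\le12$.
\item $j=1$ and $\lambda=(5)$. The value $c_5=-3$ needs a column of three boxes,
of which at most one is removed. So $c_5\geq-1$ and $c-c_5\le14$.
\item In all other cases $c-c_5\le11$.
\end{itemize}
In the module $((5,1),(4))$ we cannot have $c'=c''=-1$. So the largest exponent is
$105$, and it comes from this module with $c'=-c''=\pm1$.

This module has a basis $\alpha_1,\dots,\alpha_5$ and a symmetric form with
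$\langle\alpha_i,\alpha_i\rangle=[2]=q+q^{-1}$,
$\langle\alpha_i,\alpha_{i\pm1}\rangle=1$, and all other products zero. Put
$E_ix=\langle\alpha_i,x\rangle\alpha_i$. Up to monomial factors, $\s_i^{\pm1}$
acts as $1-q^{\mp1}E_i$. The projections in steps 1 and 4 are $E_1/[2]$. Step 2
contributes $(y_1^-y_2^+E_1+y_1^+y_2^-E_3)/[2]$.

The vector $\s_4^{-1}\s_3\s_2^{-1}\alpha_1=\alpha_1-q\alpha_2+\alpha_3-q\alpha_4$
has products $q^{-1}$ and $q^{-1}-q$ with $\alpha_1$ and $\alpha_3$. In step 3 the
four crossings send $\alpha_1,\alpha_3$ to $q^{-2}\alpha_3,q^{-2}\alpha_1$. The
two twists then fix $\alpha_1$ and multiply $\alpha_3$ by $q^{-6}q^{8}=q^2$. In
step 4, the functional $\langle\alpha_1,\s_2\s_3^{-1}\s_4\,\cdot\,\rangle$ takes
the values $q$ and $q-q^{-1}$ on $\alpha_1$ and $\alpha_3$. So steps 1--4
contribute a unit of $\Omega$ times
\begin{equation}\label{difference}
y_1^-y_2^+-y_1^+y_2^-=\theta z[2]\,(r_2-r_1).
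\end{equation}

In step 5 the crossings send $\alpha_1$ to $q^{-3}\alpha_2$. The projection sends
$\alpha_2$ to $([2]\alpha_3-\alpha_4)/[3]$, where $[3]=[2]^2-1$. This vector is
killed by $E_4$, so the rest of step 5 acts on it by a monomial. The comparator
acts by its identity coefficient, which is a unit of $\tilde R$ by
Proposition~\ref{comparator}(3). The last crossings, followed by the product with
$\alpha_1$, send $\alpha_3$ to $q^3$ and $\alpha_4$ to $0$. Hence
\begin{equation}\label{Phi}
\Phi_n=\chi^n\bigl(\omega\,(r_1-r_2)+\cdots\bigr),
\end{equation}
where $\omega\neq0$ is a unit of $\tilde R$. The dots stand for finitely many
terms $\chi_1^n\varphi(r_1,r_2)$ in which $\chi_1$ has negative degree in $t$.

\emph{The leading term of $\Psi_n$.} Now $U$ is replaced by $e$, and $E$ is pulled
out of the braid up to the crossing in step 5. By (\ref{gate}), this crossing and
the comparator become a non-zero multiple of $\s-1/\delta$ on positions $4,5$.
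Five objects remain.

If $c_1=c_4=-1$, then $c-c_5\le9$, with equality only for the module
$((4,1),(3))$ and $c_5=-1$. So the largest exponent is $87$, and all other terms
have exponent at most $86$. The computation is the same as before, with two
changes. The projection in step 5 is $E_3/[2]$, and it is followed by the non-zero
factor $vq-1/\delta$. The two twists in step 3 cancel, so the factor $q^2$ is
lost. Hence
\begin{equation}\label{Psi}
\Psi_n=\chi'^{\,n}\bigl(\omega'(q^{-2}y_1^-y_2^+-y_1^+y_2^-)+\cdots\bigr),
\qquad\omega'\ne0 .
\end{equation}

\emph{Solving the equation.} Write $\Phi_n(r_0+\beta_0s,r_0)=P_n+sQ_n$. The parity
of the skein value of a link depends only on its number of components. So $P_n$
and $Q_n$ lie in $R$ after multiplication by a common power of $vz$. By
(\ref{Phi}) and Corollary~\ref{extension}, $\chi^{-n}P_n\to0$ and
$\chi^{-n}Q_n\to\omega\beta_0$ in $\tilde R$. The same limits hold with respect
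to the degree in $q$.

For large $n$ the normalized $Q_n$ is therefore non-zero and a unit of
$\tilde R$. It is then a unit of $\hat R$, and by Proposition~\ref{ring}(4) a unit
of $R$. So $s_n=-P_n/Q_n$ lies in $R$ and tends to $0$. By
Proposition~\ref{ring}(1), $s_n\in\Delta_2$ for large $n$. Take the sites given by
Proposition~\ref{port} for $s=s_n$ and $s=0$. Then $\Phi=0$.

The degree of $s_n$ in $q$ tends to $-\infty$. So, with respect to this degree,
the bracket in (\ref{Psi}) tends to $\omega'(q^{-2}-1)y^+y^-$, evaluated at
$r=r_0$. This limit is not zero, because $r_0$ is invariant under
$q\mapsto-q^{-1}$ while the eigenvalues of $vz\s-\eta$ are not. Hence $\Psi\ne0$
for large $n$.
\end{proof}

\section{Knots with prescribed polynomials}

\begin{proposition}\label{span}
The additive group generated by the values of retractable tangles $1\to1$
contains a non-zero ideal of $\Lambda$ in the Homfly case, and of $\Z[t^{\pm1}]$
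in the Jones case.
\end{proposition}

\begin{proof}
Composition with $h^{\pm1}$ makes this group a $\Z[\theta^{\pm1}]$-module. In the
Jones case it contains $1$ and $u_0$. So it contains
$(1-\theta)(t+t^{-1})=t^{-1}(1-t^4)$, and hence all multiples of $1-t^4$.

In the Homfly case take an upward strand and a band. Apply $n$ full twists, then
the crossing $\s$, and close the single strand. This tangle is retractable. By the
facts recalled in Section~\ref{braid}, its value has the form
$$x_n=A\theta^{in}+\theta^{jn}(A_+t^n+A_-t^{-n}),\qquad A_\pm\ne0 .$$
The elements $f_n=\theta^{-jn}(x_{n+1}-\theta^ix_n)$ are not all zero, and
$f_{n+1}+f_{n-1}=(z^2+2)f_n$. So their span over $\Z[\theta^{\pm1}]$ is a non-zero
$\Lambda$-submodule of the fraction field of $\Lambda$. It therefore contains a
non-zero ideal.
\end{proof}

\begin{proof}[Proof of Theorems \ref{homfly} and \ref{jones}]
Close a retractable tangle $U:1\to1$ by a clasp, so that $1$ gives the unknot and
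the powers of $h$ give twist knots. The polynomial of the resulting knot $K(U)$ is
$1+(u-1)P_1$. Here $P_1\neq0$, since $K(h)$ is a trefoil or the figure-eight knot.

Let $f_0\ne0$ lie in the ideal of Proposition~\ref{span}, and put
$\Theta=P_1\Psi f_0$. Given $f$, write $f_0f=\sum\pm u_i'$, where the $u_i'$ are
values of retractable tangles $V_i$. Starting from $U=1$, apply the operations
$\Gamma_\pm(\,\cdot\,,V_i)$ in turn. We obtain a tangle $U$ of value
$1+\Psi f_0f$, and $K(U)$ has polynomial $1+\Theta f$. In particular $\Theta$ is a
polynomial. Each operation adds a split unknot and one band, so $K(U)$ is ribbon.

Now let $L$ be a non-trivial knot, and let $V_L$ be a band tied in $L$. This tangle
is retractable. Its value is non-zero, because it equals $1$ at $v=1$, $z=0$. The
ribbon knot
$$K=K\bigl(\Gamma_-(\Gamma_+(U,V_L),V_L)\bigr)$$
again has polynomial $1+\Theta f$. It lies in a solid torus with core $L$, which
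follows the outer copy of $V_L$ and contains the rest of $K$. A meridional twist of
this solid torus replaces $V_L$ by $hV_L$, and so changes the polynomial. Therefore
$K$ does not lie in a ball in the solid torus, and it is a satellite of $L$. By
Schubert \cite{Sch}, the bridge number of a satellite is at least that of its
companion. Since $L$ is arbitrary, the theorems follow.
\end{proof}

Taking connected sums, we get:

\begin{corollary}
Let $K$ be any knot. Every polynomial congruent to $P(K)$ modulo $\Theta P(K)$ is
the Homfly polynomial of knots which are concordant to $K$ and have arbitrarily
large braid index. The same holds for the Jones polynomial.
\end{corollary}

\begin{remark}\rm
These results fall short of a complete description of the Homfly or Jones
polynomials. Some modulus is necessary, since $P(v,v^{-1}-v)=1$ for every knot.
Our $\Theta$ comes from an existence theorem, and we have determined neither the
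best modulus nor which residue classes occur. We make no claim about Vassiliev
invariants which do not come from the Homfly polynomial.
\end{remark}

\begin{thebibliography}{ALM24}

\bibitem[ALM24]{ALM}
A.~Anokhina, E.~Lanina, and A.~Morozov, \emph{Planar decomposition of the HOMFLY
polynomial for bipartite knots and links}, arXiv:2407.08724.

\bibitem[Ber90]{Ber}
V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean
fields}, Math. Surveys Monogr. \textbf{33}, Amer. Math. Soc., 1990.

\bibitem[DL00]{DL}
O.~T. Dasbach and X.-S. Lin, \emph{The Bennequin number of $n$-trivial closed
$n$-braids is negative}, arXiv preprint, October 2000.

\bibitem[EF16]{EF}
S.~Eliahou and J.~Fromentin, \emph{A remarkable 20-crossing tangle},
arXiv:1610.05560.

\bibitem[EKT03]{EKT}
S.~Eliahou, L.~H. Kauffman, and M.~B. Thistlethwaite, \emph{Infinite families of
links with trivial Jones polynomial}, Topology \textbf{42} (2003), 155--169.

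\bibitem[FW87]{FW}
J.~Franks and R.~F. Williams, \emph{Braids and the Jones polynomial}, Trans. Amer.
Math. Soc. \textbf{303} (1987), 97--108.

\bibitem[Hab00]{Hab}
K.~Habiro, \emph{Claspers and finite type invariants of links}, Geom. Topol.
\textbf{4} (2000), 1--83.

\bibitem[HM06]{HM}
R.~J. Hadji and H.~R. Morton, \emph{A basis for the full Homfly skein of the
annulus}, Math. Proc. Cambridge Philos. Soc. \textbf{141} (2006), 81--100.

\bibitem[Jae88]{Jae}
F.~Jaeger, \emph{Tutte polynomials and link polynomials}, Proc. Amer. Math. Soc.
\textbf{103} (1988), 647--654.

\bibitem[Kan86]{Kan}
T.~Kanenobu, \emph{Infinitely many knots with the same polynomial invariant},
Proc. Amer. Math. Soc. \textbf{97} (1986), 158--162.

\bibitem[Kaw94]{Kaw}
A.~Kawauchi, \emph{Almost identical link imitations and the skein polynomial}, in:
Knots 90, de Gruyter, 1992; and \emph{On coefficient polynomials of the skein
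polynomial of an oriented link}, Kobe J. Math. \textbf{11} (1994), 49--68.

\bibitem[KM93]{KM}
M.~Kosuda and J.~Murakami, \emph{Centralizer algebras of the mixed tensor
representations of quantum group $U_q(gl(n,\mathbb C))$}, Osaka J. Math.
\textbf{30} (1993), 475--507.

\bibitem[Mor86]{Mor}
H.~R. Morton, \emph{Seifert circles and knot polynomials}, Math. Proc. Cambridge
Philos. Soc. \textbf{99} (1986), 107--109.

\bibitem[Oht04]{Oht}
T.~Ohtsuki (ed.), \emph{Problems on invariants of knots and 3-manifolds}, Geom.
Topol. Monogr. \textbf{4}, available as: math.GT/0406190.

\bibitem[Sch54]{Sch}
H.~Schubert, \emph{\"Uber eine numerische Knoteninvariante}, Math. Z. \textbf{61}
(1954), 245--288.

\bibitem[Sei35]{Sei}
H.~Seifert, \emph{\"Uber das Geschlecht von Knoten}, Math. Ann. \textbf{110}
(1935), 571--592.

\bibitem[Str88]{Str}
V.~Strassen, \emph{The asymptotic spectrum of tensors}, J. Reine Angew. Math.
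\textbf{384} (1988), 102--152.

\end{thebibliography}
\end{document}
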